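\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\id}{\mathrm{id}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[subsection]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
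\newtheorem{corollary}{Corollary}[section]
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}

\title{Conformal nets up to stable Morita equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We classify completely rational conformal nets up to Morita equivalence, after stabilization by the hyperfinite $\mathrm{II}_1$ factor. Two nets are equivalent if and only if they have the same braided representation category and the same central charge. Our motivation is the role of conformal nets as the Clifford algebras of spin geometry on loop space. The defects that realize the equivalence are crossed products of Longo--Rehren extensions by the modular flow at a single endpoint. If one stabilizes by an injective factor of type $\mathrm{III}$ instead, the classification becomes periodic in the central charge or forgets it altogether.
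\end{abstract}

\tableofcontents

\section{Introduction}

The spinor bundle on the loop space of a string manifold, constructed by Kristel and Waldorf \cite{KW}, has as its typical fibre a Fock space with an action of the basic central extension of $L\Spin(d)$. This fibre is local along the circle. The loops supported in an interval generate a von Neumann algebra, and local algebras of this kind underlie the fusion product of spinors \cite{KW2} and the stringor bundle \cite{KLW}. Together they form a \emph{conformal net}. Following Stolz and Teichner \cite{ST}, Douglas and Henriques proposed that conformal nets play the part in elliptic cohomology that Clifford algebras play in K-theory \cite{DH}.

Clifford algebras enter K-theory through their Morita classes, which are completely known. For conformal nets, Morita theory is provided by the 3-category of Bartels, Douglas and Henriques \cite{BDH1,BDH3,BDH4}. Bimodules are replaced by \emph{defects}, and the tensor product by their \emph{fusion}. Two nets $\A$ and $\B$ are Morita equivalent if there are defects $D$ and $E$ with
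\[
D\circledast_\B E\cong 1_\A\qquad\text{and}\qquad E\circledast_\A D\cong 1_\B .
\]
Morita equivalent nets have equivalent representation categories \cite[Section 6]{DH}. The difficult problem is the opposite one, to produce defects from a coincidence of invariants. To our knowledge, the known equivalences between chiral nets all start from a concrete relation between them, such as a common subnet of finite index.

There is a natural candidate for the answer. The \emph{genus} of a completely rational net $\A$, in the sense of H\"ohn \cite{Hoehn}, consists of the unitary braided category $\Rep(\A)$, up to equivalence, and the central charge $c_\A$. The same pair is expected to classify gapped phases of matter in two dimensions \cite{Kitaev}. Nets of one genus can be very different: the moonshine net and the nets of all even unimodular lattices of rank $24$ lie in a single genus.

In this article we prove that the genus is a complete invariant, once defects are stabilized. If $P$ is a factor and $D$ is a defect, we write $D\otimes P$ for the defect obtained by placing a copy of $P$ at the marked point. We call $\A$ and $\B$ \emph{Morita equivalent over $P$} if there are defects with
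\[
(D\circledast_\B E)\otimes P\cong 1_\A\otimes P\qquad\text{and}\qquad (E\circledast_\A D)\otimes P\cong 1_\B\otimes P .
\]
When $P$ is the hyperfinite $\mathrm{II}_1$ factor $R$, we call them \emph{stably Morita equivalent}. Morita equivalence already disregards matrix algebras at the marked point, and the stable version also disregards their tracial limit.

\begin{introthm}\label{thm:A}
Two completely rational conformal nets $\A$ and $\B$ are stably Morita equivalent if and only if $\Rep(\A)$ and $\Rep(\B)$ are equivalent as unitary braided tensor categories and $c_\A=c_\B$.
\end{introthm}

This parallels the fact that two even lattices lie in the same genus exactly when they become isometric after adding a hyperbolic plane. The main part of the theorem is the existence of the defects. It is proved in three steps.
\begin{itemize}
\item We let $\A$ end and $\B$ begin at the marked point, and adjoin unitaries that carry each charge of $\A$ to the corresponding charge of $\B$. The fusion of two such defects is the identity defect tensored with a factor $Z$ of type $\mathrm{III}$ (Proposition \ref{prop:split}). This step uses the braiding.
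\item The modular flow of an interval algebra is the product of two commuting flows, one at each end. Each of them rescales the corresponding weight, at the rate $\mp\pi c/12$ (Proposition \ref{prop:weight}).
\item We take the crossed product of each defect by the flow at its marked point. This replaces $Z$ by $Z\rtimes\R^2$. If $c_\A=c_\B$, the rates cancel and $Z\rtimes\R^2$ is an injective semifinite factor, which is absorbed in the stabilization (Theorem \ref{thm:existence}).
\end{itemize}

One may also cross by a closed subgroup of $\R$. This leads to the Powers factors $R_q$ of type $\mathrm{III}_q$, $0<q<1$, and to the injective factor $R_\infty$ of type $\mathrm{III}_1$. A net is called \emph{holomorphic} if it is completely rational with trivial representation category.

\begin{introthm}\label{thm:B}
\leavevmode
\begin{enumerate}[(a)]
\item Two completely rational conformal nets are Morita equivalent over $R_\infty$ if and only if their representation categories are equivalent as unitary braided tensor categories.
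\item Two holomorphic conformal nets $\A$ and $\B$ are Morita equivalent over $R_q$ if and only if
\[
c_\A-c_\B\in \frac{6(\log q)^2}{\pi^2}\,\Z .
\]
\end{enumerate}
\end{introthm}

For example, over $R_\infty$ the nets in the fibre of the loop spinor bundle are periodic in the dimension $d$, with period exactly $16$ (Corollary \ref{cor:spin}). The following table summarizes the three cases.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|l|}\hline
\textbf{Factor $P$} & \textbf{Subgroup $\Gamma_P\subset\R$} & \textbf{Complete invariant}\\\hline\hline
$R$ & $\R$ & $\Rep(\A)$ and $c_\A$\\\hline
$R_q$ & $(2\pi/\log q)\,\Z$ & $c_\A$ modulo $6(\log q)^2/\pi^2$, for holomorphic nets\\\hline
$R_\infty$ & $0$ & $\Rep(\A)$\\\hline
\end{tabular}
\end{center}

We now describe the relation to earlier work. The first step rests on the construction of Longo and Rehren \cite{LR} and on its identification with the two-interval inclusion by Kawahigashi, Longo and M\"uger \cite{KLM}. Making an algebra semifinite by adjoining its modular flow is Takesaki's idea \cite{Tak}, and has been applied to local algebras by Witten \cite{Witten}. Here the flow has to be adjoined one end at a time, and this is where the central charge enters. The rate $\pi c/12$ is a counterpart of the modular commutator studied in physics \cite{KSKA,ZSSLK}.

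That the central charge should be an obstruction is widely expected \cite{HOW}. Sopenko has defined an index of invertible phases that conjecturally detects it \cite{Sopenko}. Jones, Sopenko and Thorngren have announced that a holomorphic net of non-zero central charge is non-trivial in their Brauer group \cite{JST}. We prove the form of the obstruction that we need, since Theorem \ref{thm:B} shows that stabilization can destroy it. On the existence side, the closest statement we know is a conjecture of M\"oller and Rayhaun \cite{MR}, which implies that rational theories of the same genus are connected by generalized orbifolds. We use no such relation. We do not prove that $R$ can be removed from Theorem \ref{thm:A}, and we do not treat $\Z/2$-graded nets.

The paper is organized as follows. Section \ref{sec:nets} sets up nets, defects and Longo--Rehren extensions, and Section \ref{sec:ends} studies the flows at the ends of an interval. The defects are constructed in Section \ref{sec:construction}. The converse statements are proved in Section \ref{sec:invariants}, and the application to spinors is in Section \ref{sec:examples}.

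\section{Conformal nets and defects}\label{sec:nets}

In this section we fix conventions, give a concrete description of the fusion of defects, and present Longo--Rehren extensions by generators and relations.

Hilbert spaces and preduals are separable, homomorphisms are normal and unital, and $\otimes$ is the spatial tensor product. Weights and conditional expectations are faithful and normal, and weights are semifinite. We use three standard facts \cite{Tak}.
\begin{enumerate}[(T1)]
\item Any two non-zero representations of a type $\mathrm{III}$ factor are unitarily equivalent.
\item If $G\subset M$ is a type $\mathrm{I}$ subfactor, then $M=G\otimes(G'\cap M)$. If $M=G\vee Q$ with $Q\subset G'$, then $Q=G'\cap M$.
\item If a subfactor $Q\subset M$ admits a conditional expectation, then $Q$ and $Q'\cap M$ generate their spatial tensor product.
\end{enumerate}

\subsection{Conformal nets and charge transport}

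We write $S^1=\R\cup\{\infty\}$. Intervals are closed, and $I'$ is the closure of $S^1\setminus I$. A \emph{conformal net} is a non-trivial irreducible local net $\A$ on $S^1$, acting on $H_\A$ with vacuum vector $\Omega$, and covariant under a projective positive energy representation $U$ of $\mathrm{Diff}^+(S^1)$. All nets are \emph{completely rational} \cite{KLM}, i.e., split, strongly additive and of finite $\mu$-index. We recall the following from \cite{GF,KLM,FH}.

The algebras $\A(I)$ are injective $\mathrm{III}_1$ factors with $\A(I)'=\A(I')$, and $\Omega$ is cyclic and separating for them. The algebras of intervals shrinking to a point intersect in $\C$. If $I$ lies in the interior of $K$, there is a type $\mathrm{I}$ factor $G$ with $\A(I)\subset G\subset\A(K)$. By (T1), there is then an isomorphism $G\cong\BB(H_\A)$ that is the identity on $\A(I)$.

The flow of a smooth vector field $h$ is implemented by $e^{itT(h)}$, where $T$ is the stress tensor and $\langle\Omega,T(h)\Omega\rangle=0$. The operators $T(h)$ and $e^{itT(h)}$ preserve the Fr\'echet space of smooth vectors for the rotations, and $t\mapsto e^{itT(h)}$ acts smoothly on it \cite{GW}. If $h$ has compact support in $\R$, then
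\begin{equation}\label{eq:GF}
\langle\Omega,i[T(h),T(g)]\Omega\rangle=\frac{c_\A}{24\pi}\int_\R h\,g'''\,dx .
\end{equation}
The modular operator of $(\A([0,\infty]),\Omega)$ is given by $\Delta^{it}=e^{itT(m)}$ with $m(x)=-2\pi x$. The modular conjugation $J$ implements $x\mapsto-x$, and $JT(h)J=T(\check h)$ with $\check h(x)=h(-x)$.

The category $\Rep(\A)$ is a unitary braided fusion category. We replace it by the equivalent strict category $\cC$ whose objects are words in the non-trivial simple objects. The braiding is written $\eps_{\mu,\lambda}\colon\mu\lambda\to\lambda\mu$. An \emph{action} of $\cC$ on a factor $M$ is a fully faithful, strict, unitary tensor functor $\rho\colon\cC\to\End(M)$.

A \emph{localization} of $\cC$ in an interval $K\subset\R$ is a realization $\rho$ of $\cC$ by DHR endomorphisms localized in $K$. It gives an action on $\A(I)$ for each $I\supset K$. Two localizations $\rho,\rho'$ are related by a \emph{transporter}. This is a family of unitaries $u_\lambda$ in the algebra of the convex hull of the two intervals, such that
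\[
u_\lambda\rho_\lambda(x)=\rho'_\lambda(x)u_\lambda,\qquad u_\mu\rho(h)=\rho'(h)u_\lambda\quad(h\colon\lambda\to\mu),\qquad u_{\lambda\mu}=u_\lambda\rho_\lambda(u_\mu).
\]
If $v$ transports $\rho$ to an interval to the right of $K$, and $w$ to an interval to the left of $K$, then the braiding is
\begin{equation}\label{eq:braid}
\rho(\eps_{\mu,\lambda})=\rho_\lambda(v_\mu^*)\,v_\mu=w_\lambda^*\,\rho_\mu(w_\lambda).
\end{equation}

\subsection{Defects and their fusion}

\begin{definition}[\cite{DH,BDH3}]
An \emph{$\A$-$\B$-defect} $D$ assigns a von Neumann algebra to every compact interval $I\subset\R$ with $0\notin\partial I$, functorially in inclusions. It equals $\A$ on negative intervals and $\B$ on positive intervals. The following conditions are required.
\begin{itemize}
\item Inclusions of intervals containing $0$ induce injective maps.
\item The algebras of two adjacent intervals commute and generate the algebra of the union.
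\item (Vacuum axiom) Let $0\in I$, and let $K\subset I$ contain an endpoint $p$ of $I$ but not $0$. Then the left and right actions of $D(K)$ on $L^2(D(I))$ extend to an action of the algebra of the doubled interval $K\cup_p\bar K$.
\end{itemize}
\end{definition}

Conformal nets satisfy the vacuum axiom themselves \cite{BDH1}. So it holds for $D$ if the $D(K)$-bimodule $L^2(D(I))$ is a multiple of the standard form of a local algebra of the net, for an interval that contains $K$ and ends at $p$.

Let $D$ be an $\A$-$\B$-defect and $E$ a $\B$-$\A$-defect. We translate $E$ so that its marked point is $10$, and we fix
\[
I_0:=[-4,14].
\]
A faithful representation of $D([-4,5])$ on $H_1\otimes H_\B$ is \emph{adapted} if its image lies in $\BB(H_1)\otimes\B([-1,5])$ and it restricts to the vacuum representation on $\B([3,5])$. A faithful representation of $E([5,14])$ on $H_\B\otimes H_2$ is adapted if its image lies in $\B([5,11])\otimes\BB(H_2)$ and it restricts to the vacuum representation on $\B([5,7])$.

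Adapted representations exist with $H_1=H_2=\C$. Indeed, by (T1) we can represent $D([-4,6])$ faithfully on $H_\B$ so that $\B([3,6])$ acts through a diffeomorphism that fixes $[3,5]$ pointwise and maps $[5,6]$ onto $[-1,5]'$. The restriction to $D([-4,5])$ is then adapted.

\begin{definition}
The \emph{fusion} $D\circledast_\B E$ has as its algebra on $I_0$ the von Neumann algebra generated by $D([-4,5])$ and $E([5,14])$ on $H_1\otimes H_\B\otimes H_2$, in adapted representations. For a factor $S$, we write $D\circledast_\B E\cong1_\A\otimes S$ if this algebra is isomorphic to $\A(I_0)\otimes S$ by an isomorphism that is the identity on $\A([-4,-3])$ and on $\A([13,14])$.
\end{definition}

\begin{remark}
These are the notions of \cite{BDH3}. There one takes faithful representations of $D([-4,6])$ and $E([4,14])$, forms their Connes fusion over $\B([5,6])\cong\B([4,5])^{\mathrm{op}}$, and lets $D([-4,5])$ and $E([5,14])$ act on it. The algebra generated is independent of the representations.

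An adapted representation $\pi$ extends to $D([-4,6])$ as $\Ad U(\varphi)\circ\pi\circ\Ad U(\chi)$. Here $\chi$ is supported in $[3,7]$ with $\chi(6)=5$, while $\varphi$ fixes $[-1,3]$ pointwise, satisfies $\varphi\chi=\id$ on $[3,5]$, and sends $5$ to $\infty$. Then $\B([5,6])$ acts as $\B([5,\infty])$. We use the mirror image for $E$. Since $H_\B=L^2(\B([5,\infty]))$, the Connes fusion is $H_1\otimes H_\B\otimes H_2$.

An isomorphism as in the definition makes $H_\A\otimes L^2(S)$ an invertible sector between the two defects. Conversely, an invertible sector is a module over the type $\mathrm{III}$ factor $\A([-3,13]')\otimes S^{\mathrm{op}}$, and so is isomorphic to $H_\A\otimes L^2(S)$. This identifies the fusion algebra with $(\A(I_0')\otimes S^{\mathrm{op}})'=\A(I_0)\otimes S$, as required.
\end{remark}

Tensoring $D$ with $P$ tensors both $D\circledast_\B E$ and $E\circledast_\A D$ with $P$. This completes the definition of Morita equivalence over $P$ given in the introduction.

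\subsection{Longo--Rehren extensions}

\begin{definition}
Let $\rho$ and $\rho'$ be actions of $\cC$ on type $\mathrm{III}$ factors $M_1$ and $M_2$. A \emph{bridge} from $\rho$ to $\rho'$ is a family of unitaries $u_\lambda$ in a von Neumann algebra containing $M_1\otimes M_2$, with $u_1=1$ and
\begin{enumerate}[(B1)]
\item $u_\lambda\,(\rho_\lambda(x)\otimes y)=(x\otimes\rho'_\lambda(y))\,u_\lambda$ for $x\in M_1$ and $y\in M_2$,
\item $u_\mu\,\rho(h)=\rho'(h)\,u_\lambda$ for $h\colon\lambda\to\mu$,
\item $u_\lambda u_\mu=u_{\lambda\mu}\,\rho(\eps_{\mu,\lambda})$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:LR}
\leavevmode
\begin{enumerate}[(a)]
\item Bridges exist. The von Neumann algebra $L$ generated by $M_1\otimes M_2$ and a bridge is unique, up to an isomorphism that preserves these generators.
\item The inclusion $M_1\otimes M_2\subset L$ is irreducible and of finite index. Let $\EE$ be its expectation. For simple $\lambda$ there are non-zero morphisms $h_\lambda\colon1\to\lambda\bar\lambda$ such that the elements $R_\lambda:=u_\lambda\rho(h_\lambda)$ satisfy $R_1=1$ and
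\[
R_\lambda x=(\rho_{\bar\lambda}\otimes\rho'_\lambda)(x)R_\lambda,\qquad \EE(R_\lambda R_\mu^*)=\delta_{\lambda\mu},\qquad z=\sum_\lambda\EE(zR_\lambda^*)R_\lambda
\]
for $x\in M_1\otimes M_2$ and $z\in L$.
\item Let $I_1,K,I_2\subset\R$ be consecutive intervals, and let $\rho,\rho'$ be localized in $I_1,I_2$. Then a transporter is a bridge between the actions on $\A(I_1)$ and $\A(I_2)$, and $L=\A(K)'\cap\A(I_1\cup K\cup I_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the situation of (c), conditions (B1) and (B2) are clear, and (B3) follows from \eqref{eq:braid}. That the relative commutant has the structure in (b) is the description of the two-interval inclusion in \cite[Theorems 9 and 33]{KLM}.

A finite index extension $\iota\colon N\to L$ is determined by its Q-system in $\End(N)$. The spaces $\Hom(\iota\sigma,\iota\sigma')$, with their products and adjoints, are expressed through this Q-system \cite{LR,BKLR}. Any two actions generate a copy of $\cC\boxtimes\cC$ in $\End(M_1\otimes M_2)$. We may therefore transport the Q-system of (c), together with the elements $u_\lambda\in\Hom(\iota(\rho_\lambda\otimes\id),\iota(\id\otimes\rho'_\lambda))$. This gives a bridge with property (b) in general.

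For uniqueness we observe that (B1)--(B3) determine the products and adjoints of the $R_\lambda$ as linear combinations of the $R_\nu$ over $M_1\otimes M_2$. Indeed, $R_\lambda R_\mu$ is $u_{\lambda\mu}$ times an element of $M_1$. By (B2), $u_{\lambda\mu}$ decomposes into the $u_\nu$ with $\nu$ simple, and by the conjugate equations $u_\nu\in M_1R_\nu$. For $0\neq k\colon\bar\lambda\lambda\to1$ we have $\rho'(k)u_{\bar\lambda}u_\lambda=\rho(k\eps_{\lambda,\bar\lambda})$, so $R_\lambda^*$ is a multiple of $\rho'(k)u_{\bar\lambda}$. Hence, if $\tilde R_\lambda$ comes from another bridge, then $z\mapsto\sum\EE(zR_\lambda^*)\tilde R_\lambda$ is a normal $*$-homomorphism. It is injective because $L$ is a factor.
\end{proof}

\begin{remark}\label{rem:basis}
We call a finite family with the properties in (b) a \emph{basis}. If $N\subset L$ has a basis, then the $N$-bimodule $L^2(L)$ is a direct sum of copies of $L^2(N)$, twisted on one side by the corresponding endomorphisms. So if a subalgebra $Q\subset N$ commutes with the basis, then $L^2(L)$ is a multiple of $L^2(N)$ as a $Q$-bimodule.
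\end{remark}

\section{Modular flow at the ends of an interval}\label{sec:ends}

This section contains the analytic input. We fix an odd smooth function $f$ that is supported in $(-\frac12,\frac12)$ and equals $-2\pi x$ near $0$, and we put $f_p(x):=f(x-p)$. Let $I\subset S^1$ have left endpoint $a\in\R$ and right endpoint $b\in\R$, with $|a-b|\geq1$. We allow $\infty\in I$. The \emph{end flows} of $\A(I)$ are the commuting flows
\[
\alpha_t:=\Ad e^{itT(f_a)},\qquad \beta_t:=\Ad e^{-itT(f_b)} .
\]
We set $\kappa_\A:=\pi c_\A/12$.

\subsection{The end weight}

\begin{proposition}\label{prop:weight}
There is a weight $\psi$ on $\A(I)$ with modular group $\sigma^\psi_t=\alpha_t\beta_t$. It satisfies
\[
\psi\circ\alpha_s=e^{-\kappa_\A s}\psi\qquad\text{and}\qquad\psi\circ\beta_s=e^{\kappa_\A s}\psi .
\]
\end{proposition}

\begin{proof}
We conjugate by a diffeomorphism that equals $x-a$ around the support of $f_a$ and $-1/(x-b)$ around the support of $f_b$. Then $I=[0,\infty]$, and $\alpha$ is generated by $f$. The flow $\beta$ is generated by a vector field $\tilde f$ that vanishes on $[-1,1]$ and equals $m$ near $\infty$. Let $g$ be the smooth vector field that equals $f+\tilde f$ on $I$ and $m$ on $I'$. Let $\omega$ be the vacuum state on $\A(I)$.

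The unitary $e^{itT(g)}\Delta^{-it}$ implements a diffeomorphism that is trivial on $I'$, so it lies in $\A(I)$. These unitaries form a $\sigma^\omega$-cocycle. By Connes' converse theorem \cite{Connes73} there is a weight $\psi$ with $[D\psi:D\omega]_t=e^{itT(g)}\Delta^{-it}$. Thus $\sigma_t^\psi=\alpha_t\beta_t$, and the relative modular operator is $\Delta_{\psi,\omega}^{it}=e^{itT(g)}$.

Since $\alpha$ commutes with $\sigma^\psi$ and $\A(I)$ is a factor, $\psi\circ\alpha_{-s}$ is a multiple of $\psi$. The multiple is a measurable character of $s$, say $e^{\kappa s}$. As $\psi$ is invariant under $\alpha_s\beta_s$, it remains to compute $\kappa$.

Because $f$ is odd, the group $U_s:=e^{isT(f)}$ commutes with $J$. It therefore differs from the standard implementation of $\alpha_s$ by a sign, which is trivial by continuity. With $\omega_s:=\omega\circ\alpha_{-s}$ we obtain
\[
U_s\,e^{itT(g)}\,U_s^*=\Delta^{it}_{\psi\circ\alpha_{-s},\,\omega_s}=e^{i\kappa st}\Delta^{it}_{\psi,\omega_s}.
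\]
The operator $\Delta_{\psi,\omega}^{-it}\Delta_{\psi,\omega_s}^{it}$ is right multiplication by $[D\omega_s:D\omega]_{-t}$. Taking vacuum expectations gives
\[
\langle\Omega,\Delta_{\omega_s,\omega}^{-it}\Omega\rangle=e^{-i\kappa st}\,\big\langle e^{itT(g)}\Omega,\;U_se^{itT(g)}U_s^*\Omega\big\rangle .
\]
The right hand side is smooth in $t$, so $\log\Delta_{\omega_s,\omega}$ has finite moments in $\Omega$. We differentiate at $t=0$ and apply Jensen's inequality, using $\|\Delta_{\omega_s,\omega}^{1/2}\Omega\|=1$:
\[
-\kappa s+\langle U_s^*\Omega,T(g)U_s^*\Omega\rangle=-\langle\Omega,\log\Delta_{\omega_s,\omega}\,\Omega\rangle\geq0 .
\]
The left hand side is smooth in $s$ and vanishes at $s=0$, so its derivative vanishes there. We have $g'''=0$ on the negative axis, and $g=f$ on $[0,1]$. Hence \eqref{eq:GF} gives
\[
\kappa=\langle\Omega,i[T(f),T(g)]\Omega\rangle=\frac{c_\A}{24\pi}\int_0^\infty ff'''\,dx=\frac{c_\A}{24\pi}\cdot\frac{f'(0)^2}{2}=\frac{\pi c_\A}{12}.\qedhere
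\]
\end{proof}

\subsection{Crossed products by end flows}

\begin{lemma}\label{lem:factor}
Let $W$ be a factor containing $\B([0,10])$, with a continuous action $\gamma$ of $\R^2$ that restricts to $\gamma_{(s,t)}=\alpha_s\beta_t$ on $\B([0,10])$. Suppose that $L^2(W)$ is a multiple of $L^2(\B([0,10]))$ as a bimodule over $\B([0,1])$, and also as a bimodule over $\B([9,10])$. Then $W\rtimes\Lambda$ is a factor for every closed subgroup $\Lambda\subset\R^2$.
\end{lemma}

\begin{proof}
We represent the crossed product on $L^2(\Lambda)\otimes L^2(W)$, with $x\in W$ acting as the function $\pi(x)\colon(s,t)\mapsto\gamma_{(-s,-t)}(x)$. A central element $z$ commutes with $\pi(W)$ and with $1\otimes W'$. We show that it commutes with $L^\infty(\Lambda)\otimes 1$. Then it is fixed by the dual action, so it lies in $\pi(W)$ and is a scalar.

As a $\B([0,1])$-bimodule, $L^2(W)$ is a multiple of $H_\B=L^2(\B([0,\infty]))$. Let $x,y\in\B([0,1])$, and put $x_r:=\Delta^{ir}x\Delta^{-ir}$ and $y_r:=\Delta^{ir}y\Delta^{-ir}$. For fixed $(s,t)$ and large $r$ we have $\gamma_{(-s,-t)}(x_r)=x_{r-s}$. The operators
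\[
x_{r-s}\,Jy_rJ=\Delta^{ir}(x_{-s}\,JyJ)\Delta^{-ir}
\]
are localized in intervals shrinking to $0$, and their vacuum expectation does not depend on $r$. So they converge weakly to the scalar $\eta_{x,y}(s):=\langle x^*\Omega,\Delta^{is}Jy\Omega\rangle$.

By dominated convergence, $\pi(x_r)(1\otimes J_Wy_rJ_W)$ converges weakly to multiplication by $\eta_{x,y}(s)$. Hence $z$ commutes with these functions. They separate the values of $s$, because $\Omega$ is cyclic for $\B([0,1])$ and $\Delta^{is}\neq1$ for $s\neq0$. The same argument at the other end separates the values of $t$. Together these continuous functions generate $L^\infty(\Lambda)$.
\end{proof}

\section{Construction of stable equivalences}\label{sec:construction}

In this section we assume given a unitary braided equivalence $\Rep(\A)\simeq\Rep(\B)$. We use it to regard one category $\cC$ as the representation category of both nets. We also fix a closed subgroup $\Gamma\subset\R$.

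\subsection{The defect associated to a braided equivalence}

Let $M_1:=\A([0,1]')$ and $M_2:=\B([-1,0]')$. Thus $0$ is the right endpoint of the first interval and the left endpoint of the second. Let $\rho^1$ be a localization for $\A$ in $[-2,-1]$, and $\rho^2$ a localization for $\B$ in $[1,2]$. Let $L$ be generated by $M_1\otimes M_2$ and a bridge $r$ from $\rho^1$ to $\rho^2$. By (T1) we may represent $L$ on $H_\A\otimes H_\B$, extending the vacuum representation of $M_1\otimes M_2$. By (B1) and Haag duality,
\begin{equation}\label{eq:rlocal}
r_\lambda\in\A([-2,1])\otimes\B([-1,2]).
\end{equation}

The flow $\gamma_s:=\Ad(e^{-isT_\A(f)}\otimes e^{isT_\B(f)})$ on $M_1\otimes M_2$ commutes with both actions and fixes their morphisms. By Lemma \ref{lem:LR} it extends to a continuous flow on $L$ that fixes the $r_\lambda$. Let $\ell(s)$, $s\in\Gamma$, be the canonical unitaries of $L\rtimes_\gamma\Gamma$.

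Both kinds of generators can be moved towards the marked point. For $0<\delta\leq1$, let $a$ and $b$ be transporters from $\rho^1$ and $\rho^2$ to localizations in $[-2\delta,-\delta]$ and $[\delta,2\delta]$. Then $r^\delta_\lambda:=b_\lambda r_\lambda a_\lambda^*$ is a bridge between these. Conditions (B1) and (B2) are clear, and (B3) follows from
\[
r_\lambda^\delta r_\mu^\delta=b_\lambda\rho^2_\lambda(b_\mu)\,r_\lambda r_\mu\,\rho^1_\mu(a_\lambda^*)a_\mu^*=b_{\lambda\mu}\,r_{\lambda\mu}\,\rho^1(\eps_{\mu,\lambda})\,a_{\mu\lambda}^* .
\]
Next, let $f^\delta_\pm$ equal $\delta f(x/\delta)$ for $\pm x\geq0$ and $f(x)$ otherwise. We put
\[
\ell^\delta(s):=\big(e^{-isT_\A(f^\delta_-)}e^{isT_\A(f)}\otimes e^{isT_\B(f^\delta_+)}e^{-isT_\B(f)}\big)\,\ell(s).
\]
The prefactor is a $\gamma$-cocycle in $\A([-\frac12,0])\otimes\B([0,\frac12])$. The perturbed action $\gamma^\delta=\Ad\ell^\delta$ is given on $M_1\otimes M_2$ by the same formula as $\gamma$, with $\delta f(x/\delta)$ in place of $f$. It fixes $r_\lambda$, $a_\lambda$ and $b_\lambda$, and hence $r^\delta_\lambda$.

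\begin{definition}
Let $I$ be a compact interval with $0$ in its interior, and let $I_-$ and $I_+$ be its two halves. Choose $\delta$ with $[-2\delta,2\delta]\subset I$. We let $D(I)\subset L\rtimes\Gamma$ be generated by $\A(I_-)\otimes\B(I_+)$, the $r^\delta_\lambda$ and the $\ell^\delta(s)$.
\end{definition}

\begin{lemma}
This defines an $\A$-$\B$-defect $D$. We have $D(I)=L_I\rtimes_{\gamma^\delta}\Gamma$, where $L_I$ is generated by $\A(I_-)\otimes\B(I_+)$ and the bridge $r^\delta$.
\end{lemma}

\begin{proof}
Other admissible choices change the generators by elements of $\A(I_-)\otimes\B(I_+)$, so $D(I)$ is well defined. Isotony and additivity follow. The generators commute with the local algebras outside $I$, which gives locality. The algebra $L_I$ is $\gamma^\delta$-invariant, which gives the crossed product description.

For the vacuum axiom, choose $\delta$ so small that $K$ is disjoint from $[-2\delta,2\delta]$. Then $D(K)$ is fixed by $\gamma^\delta$ and commutes with the basis of $L_I$. As a $D(K)$-bimodule, $L^2(D(I))=L^2(\Gamma)\otimes L^2(L_I)$ is therefore a multiple of $L^2(\A(I_-))$ or of $L^2(\B(I_+))$, by Remark \ref{rem:basis}.
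\end{proof}

We let $E$ be the $\B$-$\A$-defect obtained by exchanging the roles of $\A$ and $\B$. After moving its marked point to $10$, it is built from localizations $\rho^3$ for $\B$ in $[8,9]$ and $\rho^4$ for $\A$ in $[11,12]$, and from a bridge $s$ from $\rho^3$ to $\rho^4$.

\subsection{Splitting off the identity defect}

On $H_\A\otimes H_\B\otimes H_\A$ we consider the algebras
\[
L_1:=\big(\A([-4,0])\otimes\B([0,5])\otimes1\big)\vee\{r_\lambda\},\qquad
L_2:=\big(1\otimes\B([5,10])\otimes\A([10,14])\big)\vee\{s_\lambda\}.
\]
They commute, by \eqref{eq:rlocal} and its analogue for $s$. We put
\[
W:=L_1\vee L_2,\qquad N:=\A([-4,0])\otimes\B([0,10])\otimes\A([10,14])\subset W .
\]

\begin{lemma}\label{lem:W}
The inclusion $N\subset W$ is irreducible and of finite index. The flows on $L_1$ and $L_2$ extend to a continuous action $\gamma$ of $\R^2$ on $W$, which satisfies the hypotheses of Lemma \ref{lem:factor}. The algebra of $D\circledast_\B E$ is $W\rtimes\Gamma^2$.
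\end{lemma}

\begin{proof}
Let $R_\lambda\in L_1$ and $S_\mu\in L_2$ be the bases of Lemma \ref{lem:LR}, with expectations $\EE_1$ and $\EE_2$. By (T1), the representation of $L$ on $H_\A\otimes H_\B$ is standard. So there is a Jones projection
\[
e_1\in(M_1\otimes M_2)'=\A([0,1])\otimes\B([-1,0])
\]
with $e_1xe_1=\EE_1(x)e_1$ for $x\in L_1$. Likewise there is $e_2\in\B([10,11])\otimes\A([9,10])$ for $L_2$.

The projection $e_1$ commutes with $N$, $L_2$ and $e_2$, and similarly for $e_2$. The product $e_1e_2$ is non-zero by the split property. Compression by it defines a normal, unital, completely positive $N$-bimodule map $\EE\colon W\to N$, with $\EE(xy)=\EE_1(x)\EE_2(y)$ for $x\in L_1$ and $y\in L_2$.

The elements $V_{\lambda\mu}:=R_\lambda S_\mu$ are orthonormal for $\EE$, and their span over $N$ contains $L_1L_2$. By normality,
\[
z=\sum_{\lambda,\mu}\EE(zV_{\lambda\mu}^*)V_{\lambda\mu}\qquad\text{for all }z\in W .
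\]
Hence $\EE$ is faithful and of finite index. The element $V_{\lambda\mu}$ intertwines the identity of $N$ with $\rho^1_{\bar\lambda}\otimes\rho^2_\lambda\rho^3_{\bar\mu}\otimes\rho^4_\mu$. This endomorphism contains the identity only for $\lambda=\mu=1$, so $N'\cap W=\C$.

We let $\gamma$ act on the coefficients in $N$ and fix the $V_{\lambda\mu}$. These maps are normal, and they are $*$-homomorphisms on the span of $L_1L_2$. So they are automorphisms. The $V_{\lambda\mu}$ commute with $\B([0,1])$ and $\B([9,10])$, and Remark \ref{rem:basis} gives the hypotheses of Lemma \ref{lem:factor}.

Finally, the regular representations of $D([-4,5])=L_1\rtimes\Gamma$ and $E([5,14])=L_2\rtimes\Gamma$ are adapted, with $H_1=L^2(\Gamma)\otimes H_\A$ and $H_2=H_\A\otimes L^2(\Gamma)$. Together they generate the regular representation of $W\rtimes\Gamma^2$.
\end{proof}

We choose a type $\mathrm{I}$ factor $G$ with $\A([-2,12])\subset G\subset\A([-3,13])$, and put $G^c:=G'\cap\A(I_0)$. Then $\A(I_0)=G^c\otimes G$, and $G^c$ contains $\A([-4,-3])$ and $\A([13,14])$.

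\begin{proposition}\label{prop:split}
There is a decomposition $W=G^c\otimes Z$, compatible with the inclusions of $\A([-4,-3])$ and $\A([13,14])$ on both sides, in which $\gamma$ acts trivially on $G^c$. The factor $Z$ contains
\[
Z_0=\A([0,10]')\otimes\B([0,10])
\]
irreducibly and with finite index. On $Z_0$ we have $\gamma_{(s,t)}=\beta_s\alpha_t\otimes\alpha_s\beta_t$.
\end{proposition}

\begin{proof}
Let $v_\lambda\in\B([1,9])$ be a transporter from $\rho^2$ to $\rho^3$, and put
\[
t_\lambda:=s_\lambda v_\lambda r_\lambda .
\]
By (B1), these unitaries commute with $\B([0,10])$. We claim that they form a bridge between the actions $\rho^1$ on $\A([-4,0])$ and $\rho^4$ on $\A([10,14])$. Conditions (B1) and (B2) are inherited from the three factors. By \eqref{eq:braid} we have $\rho^3(\eps_{\mu,\lambda})=v_\lambda\rho^3_\mu(v_\lambda^*)$, and therefore
\begin{align*}
t_\lambda t_\mu&=s_\lambda s_\mu\,\rho^3_\mu(v_\lambda)\,\rho^2_\lambda(v_\mu)\,r_\lambda r_\mu\\
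&=s_{\lambda\mu}\,\rho^3(\eps_{\mu,\lambda})\,\rho^3_\mu(v_\lambda)\,\rho^2_\lambda(v_\mu)\,r_{\lambda\mu}\,\rho^1(\eps_{\mu,\lambda})
=t_{\lambda\mu}\,\rho^1(\eps_{\mu,\lambda}).
\end{align*}
This is (B3). By Lemma \ref{lem:LR}, we may identify the algebra generated by $\A([-4,0])\otimes\A([10,14])$ and the $t_\lambda$ with
\[
X:=\A([0,10])'\cap\A(I_0)=G^c\otimes\big(G\cap\A([0,10])'\big),
\]
in such a way that $t$ becomes a transporter. The second tensor factor is isomorphic to $\A([0,10]')$, by means of an isomorphism $G\cong\BB(H_\A)$ that is the identity on $\A([-2,12])$. The action $\gamma_{(s,t)}$ on $X$ agrees on generators with conjugation by $e^{-isT(f_0)}e^{itT(f_{10})}\in G$. So it is trivial on $G^c$, and equals $\beta_s\alpha_t$ on $\A([0,10]')$.

Next we show that $G^c$ commutes with the $r_\mu$. Let $w$ be a transporter from $\rho^1$ to a localization in $[-3,-2]$. The algebra $G^c$ lies in $\A([-2,11])'\cap\A(I_0)$. By Lemma \ref{lem:LR}(c), the latter is generated by $\A([-4,-2])$, $\A([11,14])$ and the unitaries $t_\lambda w_\lambda^*$. The two local algebras commute with $r_\mu$. From (B2), (B3) and \eqref{eq:braid} we get
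\[
r_\mu r_\lambda=\rho^2(\eps_{\lambda,\mu})\,r_{\lambda\mu}=\rho^2_\mu(v_\lambda^*)\,v_\lambda\,r_{\lambda\mu}.
\]
Hence
\[
r_\mu t_\lambda=s_\lambda\,\rho^2_\mu(v_\lambda)\,r_\mu r_\lambda=s_\lambda v_\lambda r_{\lambda\mu}=t_\lambda r_\mu\,\rho^1(\eps_{\mu,\lambda})^*=t_\lambda r_\mu\,\rho^1_\mu(w_\lambda^*)\,w_\lambda=t_\lambda w_\lambda^*\,r_\mu\,w_\lambda .
\]
So $r_\mu$ commutes with $t_\lambda w_\lambda^*$ as well.

There is an expectation $W\to N\to\B([0,10])$. By (T3), $X\vee\B([0,10])=G^c\otimes Z_0$. This factor lies between $N$ and $W$, so it is an irreducible subfactor of $W$ of finite index. In particular there is an expectation $W\to G^c$.

Since $s_\lambda=t_\lambda r_\lambda^*v_\lambda^*$, the algebra $W$ is generated by $G^c$ and $Z:=Z_0\vee\{r_\mu\}$, and these two algebras commute. By (T3), $W=G^c\otimes Z$. It follows that $Z_0\subset Z$ is irreducible and of finite index.
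\end{proof}

\subsection{The complementary factor}

For $P=R$, $R_q$ or $R_\infty$, let $\Gamma_P$ be the subgroup listed in the introduction. It is the group of times at which the modular group of $P$ is inner.

\begin{theorem}\label{thm:existence}
Let $k:=\kappa_\A-\kappa_\B$, and suppose that $e^{ikst}=1$ for all $s,t\in\Gamma$. Then
\[
D\circledast_\B E\cong1_\A\otimes S,
\]
where $S$ is an injective factor whose modular group is inner at all times $t\in\Gamma$. The same holds for $E\circledast_\A D$. If $\Gamma=\Gamma_P$, then $\A$ and $\B$ are Morita equivalent over $P$.
\end{theorem}

\begin{proof}
Put $S:=Z\rtimes\Gamma^2$. By Lemma \ref{lem:W} and Proposition \ref{prop:split}, the fusion algebra is $G^c\otimes S$. It is a factor by Lemma \ref{lem:factor}, and so is $S$. Injectivity passes from $Z_0$ to the finite index extension $Z$, and then to the crossed product by an abelian group. Since $S$ contains $Z_0$ unitally, it is properly infinite. Hence $S\cong G\otimes S$, and $G^c\otimes S\cong\A(I_0)\otimes S$ by an isomorphism that is the identity on $G^c$.

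Let $\psi_0$ be the product of the two weights of Proposition \ref{prop:weight} on $Z_0$. Let $\psi$ be its composite with the expectation $Z\to Z_0$. This expectation is unique, so it commutes with $\gamma$, and
\[
\psi\circ\gamma_{(s_1,s_2)}=e^{k(s_1-s_2)}\psi .
\]
The automorphisms $\sigma^\psi_t$ and $\gamma_{(t,t)}$ agree on $Z_0$. An irreducible subfactor of finite index is fixed pointwise by only finitely many automorphisms. By continuity, $\sigma^\psi_t=\gamma_{(t,t)}$ on $Z$.

Let $\hat\psi$ be the dual weight on $S$, and let $\ell(s_1,s_2)$ be the canonical unitaries. Then $\sigma_t^{\hat\psi}$ restricts to $\sigma_t^\psi$ on $Z$, and \cite[Chapter X]{Tak}
\[
\sigma_t^{\hat\psi}(\ell(s_1,s_2))=\ell(s_1,s_2)\,[D(\psi\circ\gamma_{(s_1,s_2)}):D\psi]_t=e^{ik(s_1-s_2)t}\,\ell(s_1,s_2).
\]
For $t\in\Gamma$ the phase is trivial, so $\sigma_t^{\hat\psi}=\Ad\ell(t,t)$. The statement for $E\circledast_\A D$ follows by symmetry.

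Now let $\Gamma=\Gamma_P$. The factor $S\otimes P$ is injective and properly infinite, and we determine its type.
\begin{itemize}
\item If $P=R$, then $S$ is semifinite, and $S\otimes P$ has type $\mathrm{II}_\infty$.
\item If $P=R_q$, then the Connes invariant of $S\otimes P$ contains $q$, and its modular group is inner at time $2\pi/\log q$. So it has type $\mathrm{III}_q$ \cite{Connes73}.
\item If $P=R_\infty$, then $S\otimes P$ has type $\mathrm{III}_1$.
\end{itemize}
In each of these types there is only one injective factor \cite{Connes76,Haagerup}. Hence $S\otimes P\cong G\otimes P$, and $G^c\otimes S\otimes P\cong\A(I_0)\otimes P$.
\end{proof}

The condition on $k$ says that $c_\A=c_\B$ if $\Gamma=\R$, and it is empty if $\Gamma=0$. For $\Gamma=(2\pi/\log q)\Z$ it says that $4\pi^2k/(\log q)^2\in2\pi\Z$, which is the condition in Theorem \ref{thm:B}(b). We have thus proved the ``if'' parts of Theorems \ref{thm:A} and \ref{thm:B}.

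\section{Invariants of stable equivalences}\label{sec:invariants}

In this section we prove the converse statements. Let $\A$ and $\B$ be Morita equivalent over $P\in\{R,R_q,R_\infty\}$, by arbitrary defects $D$ and $E$. After replacing $D$ by $D\otimes P$ we have
\[
D\circledast_\B E\cong1_\A\otimes P\qquad\text{and}\qquad E\circledast_\A D\cong1_\B\otimes P .
\]

\subsection{Opening a gap}

We use adapted representations with $H_1=H_2=\C$. The fusion algebra $M$ is then a subalgebra of $\B([-1,11])$, and we also identify it with $\A(I_0)\otimes P$. We put
\[
N_1:=D([-4,4]),\qquad N_2:=E([6,14]),\qquad Y:=\B([4,6])'\cap M .
\]
Since $N_1\subset\B([-1,4])$ and $N_2\subset\B([6,11])$, these two algebras generate their spatial tensor product. Let $\tau$ be a localization of $\Rep(\B)$ in $[3,4]$. Its endomorphisms preserve $N_1=D([-4,3])\vee\B([3,4])$, and we write $\hat\tau_\mu$ for their restrictions.

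\begin{lemma}\label{lem:gap}
\leavevmode
\begin{enumerate}[(a)]
\item There are an expectation $\EE\colon Y\to N_1\otimes N_2$ and elements $R_\mu\in Y$, indexed by the simple objects of $\Rep(\B)$, such that $z=\sum_\mu\EE(zR_\mu^*)R_\mu$ for $z\in Y$, and $R_\mu x=\hat\tau_{\bar\mu}(x)R_\mu$ for $x\in N_1$. If $\B$ is holomorphic, then $Y=N_1\otimes N_2$.
\item There is an isomorphism $Y\cong\A(I_0)\otimes\B([4,6]')\otimes P$ that is the identity on
\[
Q_1:=\A([-4,-3])\otimes\B([\tfrac72,4])\qquad\text{and}\qquad Q_2:=\A([13,14])\otimes\B([6,\tfrac{13}2]).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a type $\mathrm{I}$ factor $F$ with $\B([\frac72,\frac{13}2])\subset F\subset\B([3,7])$. By (T2),
\[
F'\cap M=(F'\cap\B([3,7]))\vee D([-4,3])\vee E([7,14]),\qquad Y=(F\cap\B([4,6])')\otimes(F'\cap M).
\]
So $Y$ is generated by $N_1\otimes N_2$ and $\B([4,6])'\cap\B([3,7])$.

Let $R_\mu$ be the basis of the latter algebra given by Lemma \ref{lem:LR}, for $\tau$ and a localization in $[6,7]$. It is also a basis of $\B([4,6])'\cap\B([-1,11])$ over $\B([-1,4])\otimes\B([6,11])$. Let $\EE$ be the expectation of this larger inclusion. The span $\sum_\mu(N_1\otimes N_2)R_\mu$ is a $*$-algebra, and it is weakly closed because the coefficient maps are normal. It therefore equals $Y$, and (a) follows.

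For (b), we have $F\cap\B([4,6])'\cong\B([4,6]')$ by an isomorphism that is the identity on the two $\B$-algebras in question. Let $v\in\B([3,7])$ be an isometry whose range projection is minimal in $F$. Then $x\mapsto v^*xv$ is an isomorphism $F'\cap M\to M=\A(I_0)\otimes P$. It is the identity on $\A([-4,-3])$ and $\A([13,14])$, which commute with $v$.
\end{proof}

\subsection{The representation category}

\begin{proposition}\label{prop:rep}
The categories $\Rep(\A)$ and $\Rep(\B)$ are equivalent as unitary braided tensor categories. Moreover, $N_1$ is a factor.
\end{proposition}

\begin{proof}
Let $\rho$ be a localization of $\Rep(\A)$ in $[-4,-3]$. The algebras $D([-3,4])$, $\B([4,6])$ and $E([6,13])$ commute with $\A([-4,-3])$ and $\A([13,14])$. So they lie in $\A([-3,13])\otimes P$. Hence the endomorphism $\rho_\lambda\otimes\id$ of $M$ is trivial on $\B([4,6])$ and $N_2$, and restricts to an endomorphism $\hat\rho_\lambda$ of $N_1$.

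An intertwiner in $N_1$ from $\hat\rho_\lambda$ to $\hat\rho_\mu$ commutes with $\B([4,6])$ and $N_2$. It is thus an intertwiner on all of $M$, and lies in $\Hom(\rho_\lambda,\rho_\mu)$. So $\hat\rho$ is fully faithful, and in particular $N_1$ is a factor. The mirror argument, applied to $E\circledast_\A D$, shows that $\hat\tau$ is fully faithful.

Let $\lambda$ be simple, and let $\tilde u$ be a transporter from $\rho$ to a localization in $[13,14]$. Take $0\neq h\colon1\to\bar\lambda\lambda$ and put $z:=\tilde u_{\bar\lambda}\rho(h)\neq0$. This element commutes with $\A([-3,13])\otimes P$. So it lies in $Y$, and it satisfies $zx=\hat\rho_\lambda(x)z$ for $x\in N_1$.

By Lemma \ref{lem:gap}(a), some coefficient $\EE(zR_\mu^*)$ is non-zero. A suitable slice of it is a non-zero intertwiner in $N_1$ from $\hat\tau_{\bar\mu}$ to $\hat\rho_\lambda$. Both endomorphisms are irreducible, so they are unitarily equivalent.

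For each non-trivial simple $\lambda$ we thus obtain a simple object $\Phi(\lambda)$ and a unitary $u_\lambda\in N_1$ from $\hat\rho_\lambda$ to $\hat\tau_{\Phi(\lambda)}$. We extend these to words by $u_{\lambda\mu}:=u_\lambda\hat\rho_\lambda(u_\mu)$. For $h\colon\lambda\to\mu$ we define $\Phi(h)$ by $\tau(\Phi(h))=u_\mu\rho(h)u_\lambda^*$. Then $\Phi$ is a fully faithful unitary tensor functor.

To see that $\Phi$ is braided, we compute in $D([-5,5])$ and omit $\Phi$ from the indices. Let $w$ transport $\rho$ to $[-5,-4]$, and let $v$ transport $\tau$ to $[4,5]$. On $N_1$ we have $\hat\rho_\lambda=\Ad w_\lambda^*$ and $\hat\tau_\mu=\Ad v_\mu^*$. By locality and strong additivity, $\Ad u_\mu^*=\rho_\mu$ on $\A([-5,-3])$ and $\Ad u_\lambda=\tau_\lambda$ on $\B([3,5])$. So \eqref{eq:braid} gives
\[
\hat\rho_\lambda(u_\mu^*)\,u_\mu=w_\lambda^*\rho_\mu(w_\lambda)=\rho(\eps_{\mu,\lambda}),\qquad
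u_\lambda\,\hat\tau_\mu(u_\lambda^*)=\tau_\lambda(v_\mu^*)v_\mu=\tau(\eps_{\mu,\lambda}).
\]
Since $u_{\mu\lambda}=\hat\tau_\mu(u_\lambda)u_\mu$, it follows that $u_{\lambda\mu}\,\rho(\eps_{\mu,\lambda})=u_\lambda u_\mu=\tau(\eps_{\mu,\lambda})\,u_{\mu\lambda}$. Thus $\Phi$ is braided.

By symmetry there is also a fully faithful functor in the other direction. The two categories therefore have the same finite number of simple objects, and $\Phi$ is an equivalence.
\end{proof}

\subsection{The central charge}

\begin{proposition}\label{prop:c}
If $P=R$, then $c_\A=c_\B$. If $P=R_q$ and $\B$ is holomorphic, then $e^{ikt^2}=1$ for all $t\in\Gamma_P$, where $k=\kappa_\A-\kappa_\B$.
\end{proposition}

\begin{proof}
We use the description of $Y$ in Lemma \ref{lem:gap}(b). Put
\[
\theta:=\alpha\otimes\beta\otimes\id,\qquad\theta':=\beta\otimes\alpha\otimes\id .
\]
The flow $\theta$ preserves $Q_1$ and fixes $Q_1'\cap Y$, and these two algebras generate $Y$. The flow $\theta'$ fixes $Q_2'\cap Y$. Since $N_1=Q_1\vee D([-3,\frac72])$ and $Q_2\subset N_2$, the flow $\theta$ preserves $N_1$ and fixes $N_2$, while $\theta'$ fixes $N_1$.

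Let $\EE_1\colon Y\to N_1$ be the composite of $\EE$ with the slice map of a faithful normal state on $N_2$. It is $Q_1$-bimodular, so it preserves $Q_1'\cap Y$. Hence it commutes with $\theta$.

Let $\Psi$ be the product of the two weights of Proposition \ref{prop:weight} with a state on $P$ whose modular group is trivial on $\Gamma_P$. Then
\[
\sigma_t^\Psi=\theta_t\theta_t'\quad(t\in\Gamma_P),\qquad\Psi\circ\theta_{-s}=e^{ks}\Psi\quad(s\in\R).
\]
Fix a faithful normal state $\varphi$ on $N_1$ and a time $t\in\Gamma_P$, and put
\[
w:=[D\Psi:D(\varphi\circ\EE_1)]_t\in Y,\qquad d:=[D(\varphi\circ\theta_{-t}):D\varphi]_t\in N_1 .
\]
Then $\theta_t(x)w=w\sigma_t^\varphi(x)$ for $x\in N_1$. Connes cocycles are unchanged by composing with $\EE_1$, so the chain rule gives $\theta_t(w)\,d=e^{ikt^2}w$. For $b\in N_2$, the element $y:=\EE_1(wb)$ therefore satisfies
\begin{equation}\label{eq:y}
\theta_t(x)\,y=y\,\sigma_t^\varphi(x)\quad(x\in N_1),\qquad\theta_t(y)\,d=e^{ikt^2}y .
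\end{equation}

Suppose that $y\neq0$. Since $N_1$ is a factor, the first equation shows that $y$ is a multiple of a unitary, and we normalize it. Then $\theta_t=\Ad y\circ\sigma_t^\varphi$ on $N_1$, and $d=y\sigma_t^\varphi(y^*)$. Hence
\[
\theta_t(y)\,d=y\,\sigma_t^\varphi(y)\,y^*\cdot y\,\sigma_t^\varphi(y^*)=y ,
\]
and \eqref{eq:y} gives $e^{ikt^2}=1$.

If $P=R$, we take $b=1$. Then $y\to1$ weakly as $t\to0$. So $e^{ikt^2}=1$ for all small $t$, and $k=0$. If $\B$ is holomorphic, then $Y=N_1\otimes N_2$, and for every $t\in\Gamma_P$ there is some $b$ with $y\neq0$.
\end{proof}

Propositions \ref{prop:rep} and \ref{prop:c} give the ``only if'' parts of Theorems \ref{thm:A} and \ref{thm:B}. This completes their proofs.

\section{Spinors on the circle and holomorphic nets}\label{sec:examples}

We return to the fibre of the spinor bundle on loop space. For $d\geq5$, let $\mathcal{S}_d$ be the net generated by the basic central extension of $L\Spin(d)$ on the even part of the Fock space of odd spinors on the circle \cite[Section 6.2]{KW}. This is the even part of $d$ free fermions. It is completely rational, with central charge $d/2$.

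Its representation category has global dimension $4$ and contains a fermion, and its spinor objects have twist $e^{2\pi id/16}$ \cite{Boeck}. By Kitaev's sixteenfold way \cite{Kitaev}, two of these categories are equivalent exactly when the twists agree. Let $\mathcal{E}_8$ be the holomorphic net of the $E_8$ lattice, which has central charge $8$. Theorems \ref{thm:A} and \ref{thm:B}(a) give the following.

\begin{corollary}\label{cor:spin}
The net $\mathcal{S}_{d+16}$ is stably Morita equivalent to $\mathcal{S}_d\otimes\mathcal{E}_8$. The nets $\mathcal{S}_d$ and $\mathcal{S}_{d'}$ are Morita equivalent over $R_\infty$ if and only if $d\equiv d'\pmod{16}$.
\end{corollary}

Holomorphic nets are invertible objects of the 3-category \cite{DH}, and no classification of them up to isomorphism is in sight for large central charge. Theorems \ref{thm:A} and \ref{thm:B}(b) apply to all of them.

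\begin{corollary}
Every holomorphic conformal net of central charge $8n$, $n\in\mathbb{N}$, is stably Morita equivalent to $\mathcal{E}_8^{\otimes n}$. If $p\in\mathbb{N}$ and $q=\exp(-2\pi\sqrt{p/3})$, then $\mathcal{E}_8^{\otimes n}$ and $\mathcal{E}_8^{\otimes n'}$ are Morita equivalent over $R_q$ if and only if $n\equiv n'\pmod p$.
\end{corollary}

For $p=36$, the period in the central charge is that of $576$ free fermions, the number that appears in the periodicity conjecture of \cite{DH}. However, every period occurs for a suitable Powers factor, so this mechanism does not single out $576$.

\end{document}
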